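\documentclass[11pt]{amsart}

\usepackage{amsfonts, amssymb, amsmath, amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\op}{\mathrm{op}}

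\begin{document}
\title{C*-algebras encoded in simplices of traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the convex structure of a trace simplex can encode an arbitrary tracial C*-algebra $D$: there is a C*-algebra $B$ such that every unital C*-algebra with the same trace simplex as $B$ contains, in one of its tracial completions, a trace preserving Jordan image of $D$. We obtain a simple exact C*-algebra whose trace simplex is not that of any nuclear C*-algebra, and a simple C*-algebra whose trace simplex is not that of any exact C*-algebra. The trace simplex of the free group on $\kappa$ generators arises from a nuclear C*-algebra if and only if $\kappa\leq\aleph_1$. For metrizable simplices the method gives obstructions to lifting group actions. In particular, $\SL_3(\Z)$ has an action on the Poulsen simplex that is not induced by an action on any unital C*-algebra.
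\end{abstract}

\maketitle

\section{Introduction}
Every metrizable Choquet simplex is the tracial state space of a simple, unital AF C*-algebra (\cite{goodearl, blackadar, EHS}). So the trace simplex of a separable C*-algebra, taken as an abstract compact convex set, can never reveal a failure of finite dimensional approximation. For example, the full C*-algebras of the countable non-abelian free groups all have the Poulsen simplex as their trace simplex (\cite{OSV}; see also \cite{ISV}), and so does a suitable AF C*-algebra. Moodie and Robert extended the realization theorem to cones of lower semicontinuous traces, and stated it for cones of any size (\cite[Theorem 1.1]{MR}). We prove here that large simplices behave in the opposite way: a trace simplex can force any given tracial C*-algebra to appear in all of its realizations.

For a unital C*-algebra $A$, let $T_1(A)$ denote its tracial state space. This is a Choquet simplex (see \cite{BR}). By an isomorphism of compact convex sets we mean an affine homeomorphism. Given a nonempty closed face $F$ of $T_1(A)$, we write $\overline{A}^F$ for the uniform tracial completion of $A$ with respect to $F$ (see Section \ref{sec:affine}). A Jordan homomorphism is a linear map that preserves adjoints and squares. The free group on $\kappa$ generators is denoted by $\F_\kappa$, and its full C*-algebra by $C^*(\F_\kappa)$.

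\begin{theorem}\label{main}
Let $D$ be a unital C*-algebra with $T_1(D)\neq\varnothing$. There exist a compact Hausdorff space $X$ and a unital C*-subalgebra $B\subseteq C(X,M_6(D))$ with the following property. If $A$ is any unital C*-algebra such that $T_1(B)$ is isomorphic to $T_1(A)$, or to a closed face of $T_1(A)$, then there exist a closed face $F$ of $T_1(A)$ and a unital Jordan homomorphism
\[
\Phi\colon D\to \overline{A}^F
\]
such that $\tau\mapsto \tau\circ\Phi$ is an isomorphism from $F$ onto $T_1(D)$.

Moreover, $C^*(\F_\kappa)$ has the same property as $B$ for all sufficiently large $\kappa$.
\end{theorem}

No map between $A$ and $B$ is assumed in this theorem. Jordan homomorphisms appear because $A$ and $A^{\op}$ have the same traces. One cannot ask for $\Phi$ to be onto, since tensoring $A$ with a monotracial algebra leaves $T_1(A)$ unchanged.

Theorem \ref{main} and its proof show that the range of the invariant $T_1(\cdot)$ depends on the class of C*-algebras considered.

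\begin{theorem}\label{classes}
\begin{enumerate}[\rm (i)]
\item There is a simple, unital, exact C*-algebra whose trace simplex is not isomorphic to that of any unital nuclear C*-algebra.
\item There is a simple, unital C*-algebra whose trace simplex is not isomorphic to that of any unital exact C*-algebra.
\item The simplex $T_1(C^*(\F_\kappa))$ is isomorphic to the trace simplex of a unital nuclear C*-algebra if and only if $\kappa\leq \aleph_1$.
\end{enumerate}
\end{theorem}

It follows that the implication (ii)$\Rightarrow$(i) of \cite[Theorem 1.1]{MR} fails for non-metrizable cones (Corollary \ref{cones}). Its proof realizes an arbitrary dimension group by an AF C*-algebra, a step that needs a bound on the cardinality. The metrizable case of that theorem, and the equivalence of its conditions (ii), (iii) and (iv), are not affected.

The algebras in Theorem \ref{classes} (i) and (ii) are necessarily non-separable. For metrizable simplices, obstructions of the same origin appear when a group acts. Let us say that an action of a group $G$ on a simplex $K$ \emph{lifts} to a unital C*-algebra $A$ if there is an action of $G$ on $A$ for which $T_1(A)$ is equivariantly isomorphic to $K$. Every action on a Bauer simplex lifts, namely to the continuous functions on the extreme boundary. The question of lifting actions from the Elliott invariant is raised, for example, in \cite[Section 4]{jacelon}. The next theorem shows that the traces alone can prevent this.

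\begin{theorem}\label{actions}
\begin{enumerate}[\rm (i)]
\item The action of $\Sym(\N)$ on the Poulsen simplex $T_1(C^*(\F_{\aleph_0}))$, by permutation of the generators, does not lift to a point-norm continuous action on any unital nuclear C*-algebra.
\item Let $\Gamma$ be a countable group containing $\Z^2\rtimes \SL_2(\Z)$, for example $\SL_n(\Z)$ with $n\geq 3$. Then $\Gamma$ has an action on the Poulsen simplex that does not lift to any unital C*-algebra.
\end{enumerate}
\end{theorem}

In particular, if $T_1(A)$ is the Poulsen simplex, then the homomorphism $\Aut(A)\to \Aut(T_1(A))$ does not split.

Theorems \ref{classes} (iii) and \ref{actions} (i) use the negative solution of the Connes embedding problem (\cite{MIP}). The other statements above do not.

The proof of Theorem \ref{main} starts from a simple observation: a positive contraction with trace close to $0$ or $1$ is close to a scalar in the 2-norm. Thus the convex structure alone tells us how certain elements of $A$ multiply at those traces that correspond to characters of $B$, and hence at mixtures of such traces. Now, a trace may be very far from a mixture of characters and still agree with one on each of many subalgebras generated by few generators. A continuous affine function depends on only countably many generators, so a free set theorem lets us transfer our knowledge of products to traces of this kind. The result is a map defined on $M_6(D)_{\sa}$ that respects sums and products of commuting elements. Gleason's theorem then makes it linear on $D$.

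The closest earlier work is Wehrung's construction of a dimension group of cardinality $\aleph_2$ that is not the $K_0$-group of any von Neumann regular ring (\cite{wehrung}; see also \cite{wehrunglifting}). The idea of using a free set theorem against a realization problem is taken from there. Wehrung's theorem concerns projections. It does not decide the questions above, since many dimension groups have the same state space. The rigidity of maps that respect commuting elements goes back to Dye, Gleason, and Kochen and Specker (\cite{dye, gleason, KS}). The use of 2-cocycles in Theorem \ref{actions} (ii) follows Nicoara, Popa and Sasyk (\cite{NPS}), and the proof by Ioana, Spaas and Wiersma that $C^*(\SL_3(\Z))$ fails the local lifting property (\cite{ISW}). We do not know whether the trace simplex of every unital nuclear C*-algebra is that of an AF C*-algebra.

The paper is organized as follows. In Section \ref{sec:affine} we lift affine functions to elements of the algebra. Section \ref{sec:piecewise} deals with maps that are homomorphisms on commutative subalgebras. In Section \ref{sec:transfer} we construct $B$ and prove the transfer theorem. Theorems \ref{main} and \ref{classes} are proved in Section \ref{sec:proofs}, and Theorem \ref{actions} in Section \ref{sec:actions}.

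\section{Affine functions on simplices of traces}\label{sec:affine}
Throughout this section $A$ denotes a unital C*-algebra.

\subsection{Tracial completions}
For $\tau\in T_1(A)$, set $\|a\|_{2,\tau}=\tau(a^*a)^{1/2}$ and let $\pi_\tau$ be the GNS representation. Let $F\subseteq T_1(A)$ be nonempty, closed and convex. Then $\overline A^F$ is the C*-algebra of norm bounded sequences in $A$ that are Cauchy for the seminorm $\sup_{\tau\in F}\|\cdot\|_{2,\tau}$, modulo those that tend to $0$ in this seminorm (\cite{ozawadixmier}). Each $\tau\in F$ extends to $\overline A^F$ by taking limits, and these extensions are jointly faithful. Likewise, $\pi_\tau$ extends to a trace preserving *-homomorphism $\overline A^F\to\pi_\tau(A)''$.

\subsection{Lifting affine functions}
Let $\Aff(K)$ denote the space of continuous, real valued, affine functions on a compact convex set $K$. If $K\subseteq T_1(A)$, then the functions $\hat a(\tau)=\tau(a)$, with $a\in A_{\sa}$, are dense in $\Aff(K)$ (\cite[Corollary I.1.5]{alfsen}). The following refinement is well known (cf.\ \cite{CP}).

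\begin{lemma}\label{lifting}
Let $K$ be a closed face of $T_1(A)$. Let $f\in \Aff(K)$ with $0\leq f\leq 1$, and let $\epsilon>0$. Then there exists $a\in A$ with $0\leq a\leq 1$ and $\|\hat a-f\|<\epsilon$.
\end{lemma}

\begin{proof}
After rescaling, we must show that the unit ball of $A_{\sa}$ has dense image in the unit ball of $\Aff(K)$. By the Hahn--Banach theorem, it suffices to show that $\|\ell\|\leq\|\varphi\|$ for every $\ell\in\Aff(K)^*$, where $\varphi$ is the hermitian functional on $A$ given by $\varphi(a)=\ell(\hat a)$.

Since $\ell$ is a difference of positive functionals, $\varphi=s\sigma-t\tau$ for some $\sigma,\tau\in K$ and $s,t\geq 0$. Let $\varphi=\varphi_+-\varphi_-$ be the Jordan decomposition. By its uniqueness, $\varphi_+$ and $\varphi_-$ are unitarily invariant, hence tracial. The support $z\in A^{**}$ of $\varphi_+$ is then central, so $\varphi_+=\varphi(z\,\cdot)\leq s\sigma$. Similarly, $\varphi_-\leq t\tau$. As $K$ is a face, $\varphi_\pm=\|\varphi_\pm\|\tau_\pm$ with $\tau_\pm\in K$. Thus
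\[
\ell(g)=\|\varphi_+\|g(\tau_+)-\|\varphi_-\|g(\tau_-)
\]
for $g=\hat a$, and by density for all $g\in\Aff(K)$. Hence $\|\ell\|\leq\|\varphi_+\|+\|\varphi_-\|=\|\varphi\|$.
\end{proof}

\begin{lemma}\label{sharp}
Let $K$ be a closed face of $T_1(A)$, let $Z\subseteq K$, and let $h\colon Z\to[-1,1]$. Suppose that for every continuous $u\colon[-1,1]\to[0,1]$ the function $u\circ h$ extends to some $f\in\Aff(K)$ with $0\leq f\leq 1$. Then for every $\epsilon>0$ there exists a self-adjoint contraction $a\in A$ such that
\[
\|a-h(\tau)1\|_{2,\tau}\leq\epsilon\quad\hbox{for all }\tau\in Z.
\]
\end{lemma}

\begin{proof}
Divide $[-1,1]$ into $n$ equal intervals. Let $u_k$ be the continuous function that increases linearly from $0$ to $1$ on the $k$-th interval and is constant on either side of it. Then $t=-1+\frac2n\sum_k u_k(t)$ on $[-1,1]$. By Lemma \ref{lifting}, there are $0\leq a_k\leq 1$ with $|\tau(a_k)-u_k(h(\tau))|<n^{-2}$ for all $\tau\in Z$. Set $a=-1+\frac2n\sum_k a_k$.

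Let $\tau\in Z$. If $u_k(h(\tau))\in\{0,1\}$, then $\|a_k-u_k(h(\tau))\|_{2,\tau}\leq 1/n$, because $a_k^2\leq a_k$ and $(1-a_k)^2\leq 1-a_k$. This covers all $k$ with at most one exception, and for that one the norm is at most $1$. Hence $\|a-h(\tau)\|_{2,\tau}\leq 4/n$.
\end{proof}

By a \emph{word} we mean a monomial $w$ in two non-commuting variables. Let $a,a'$ be contractions, $s,s'\in[-1,1]$, and $\tau$ a tracial state. Replacing one letter at a time gives
\begin{equation}\label{words}
\|a-s\|_{2,\tau},\ \|a'-s'\|_{2,\tau}\leq\delta\quad\Longrightarrow\quad |\tau(w(a,a'))-w(s,s')|\leq k\delta
\end{equation}
for all words $w$ of length at most $k$.

\section{Piecewise homomorphisms}\label{sec:piecewise}
The terminology of this section follows \cite{vdBH}.

\begin{definition}
Let $E$ and $N$ be unital C*-algebras. A map $\phi\colon E_{\sa}\to N_{\sa}$ is a piecewise homomorphism if it is unital, $\R$-linear and multiplicative on the self-adjoint part of each unital commutative C*-subalgebra of $E$.
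\end{definition}

\begin{lemma}\label{moments}
Let $\phi$ be a map from the unit ball of $E_{\sa}$ to $N_{\sa}$. Let $\mathcal T\subseteq T_1(E)\times T_1(N)$ be a set of pairs whose second coordinates are jointly faithful on $N$. Suppose that
\[
\tau\big(w(\phi(d),\phi(e))\big)=\rho(w(d,e))
\]
for all $(\rho,\tau)\in\mathcal T$, all words $w$, and all commuting $d,e$ in the unit ball of $E_{\sa}$. Then $\phi$ extends to a piecewise homomorphism.
\end{lemma}

\begin{proof}
If $d_1,\dots,d_m$ commute and $t_1,\dots,t_m\in\R$, the words of length two give
\[
\Big\|\sum_j t_j\phi(d_j)\Big\|_{2,\tau}=\Big\|\sum_j t_jd_j\Big\|_{2,\rho}.
\]
So $\phi$ preserves linear relations among commuting elements. It therefore extends, by homogeneity, to a map that is linear on commuting elements. Next let $P$ be a polynomial in two non-commuting variables, and let $d,e$ be commuting self-adjoint contractions with $P(d,e)=0$. Applying the hypothesis to the words in $P^*P$ we get $P(\phi(d),\phi(e))=0$. In particular, $\phi(1)=1$, $\phi(d^2)=\phi(d)^2$, and commuting elements have commuting images. Multiplicativity follows by polarization.
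\end{proof}

For von Neumann algebras, the next theorem is contained in the solution of the Mackey--Gleason problem (\cite{BW}). We need it for arbitrary unital C*-algebras. The proof uses matrix coordinates, in the manner of \cite{dye}.

\begin{theorem}\label{linearity}
Let $D$ and $N$ be unital C*-algebras and let $\phi\colon (M_6\otimes D)_{\sa}\to N_{\sa}$ be a piecewise homomorphism. Then $d\mapsto\phi(1\otimes d)$ extends to a unital Jordan homomorphism from $D$ to $N$.
\end{theorem}

\begin{proof}
Gleason's theorem states that, for $n\geq 3$, a nonnegative orthogonally additive function on the projections of $M_n$ extends to a linear functional (\cite{gleason}). Apply it to $\omega\circ\phi$, for each state $\omega$ of $N$, and use the spectral theorem. We find that $\phi$ is linear on the self-adjoint part of every unital copy of $M_6$ in $M_6\otimes D$. On each such copy it is therefore a Jordan homomorphism, and it preserves the products $ab+ba$ and $abc+cba$.

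Let $(f_{ij})$ be the matrix units of $M_6$. For any unitaries $u_1,\dots,u_6\in D$, the elements $f_{ij}\otimes u_i^*u_j$ span a unital copy of $M_6$. For $i\neq j$ and $u\in D$ unitary, set
\[
p_i=\phi(f_{ii}\otimes 1),\qquad s_{ij}(u)=f_{ij}\otimes u+f_{ji}\otimes u^*,\qquad v_{ij}(u)=p_i\,\phi(s_{ij}(u))\,p_j.
\]
The $p_i$ are orthogonal projections with sum $1$, and $v_{ij}(u)^*=v_{ji}(u^*)$. For distinct $i,j,k$, each of the identities
\begin{align*}
s_{ij}(u)&=f_{ii}s_{ij}(u)f_{jj}+f_{jj}s_{ij}(u)f_{ii},\\
s_{ij}(u)^2&=(f_{ii}+f_{jj})\otimes 1,\\
s_{ik}(uu')&=s_{ij}(u)s_{jk}(u')+s_{jk}(u')s_{ij}(u)
\end{align*}
takes place in one of the copies just described. Applying $\phi$, we get
\[
\phi(s_{ij}(u))=v_{ij}(u)+v_{ji}(u^*),\quad v_{ij}(u)v_{ji}(u^*)=p_i,\quad v_{ij}(u)v_{jk}(u')=v_{ik}(uu').
\]
So the $p_i$ and the $v_{ij}(1)$ form a system of matrix units. Use it to write $N=M_6\otimes N_0$ and $v_{ij}(u)=f_{ij}\otimes\theta_{ij}(u)$. Then $\theta_{ij}(u)\theta_{jk}(u')=\theta_{ik}(uu')$. Taking $u=1$, and then $u'=1$, shows that $\theta_{ij}$ does not depend on $i$ and $j$. We thus have a homomorphism $\theta$ from the unitary group of $D$ to that of $N_0$. By linearity on the copies of $M_6$,
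\begin{equation}\label{Pu}
\phi\Big(\sum_{i,j} f_{ij}\otimes u_i^*u_j\Big)=\sum_{i,j} f_{ij}\otimes \theta(u_i)^*\theta(u_j),
\end{equation}
and $\phi(Q\otimes1)=Q\otimes 1$ for every real symmetric $Q\in M_6$.

Let $g\in D_{\sa}$. Then $\phi(1\otimes g)$ commutes with all these $Q\otimes 1$, which generate $M_6\otimes 1$. Hence $\phi(1\otimes g)=1\otimes\phi_0(g)$ for some $\phi_0(g)\in N_0$, and $\phi(Q\otimes g)=Q\otimes\phi_0(g)$. We claim that, for $t_1,\dots,t_6\in\R$ and unitaries $u_1,\dots,u_6\in D$,
\begin{equation}\label{annihilate}
\Big(\sum_j t_ju_j\Big)g=0\quad\Longrightarrow\quad\Big(\sum_j t_j\theta(u_j)\Big)\phi_0(g)=0.
\end{equation}
We may assume that some $t_l$ is nonzero. Set $P=\sum_{i,j} f_{ij}\otimes u_i^*u_j$ and $Q=(t_it_j)_{i,j}$. The $(i,l)$ entry of $P(Q\otimes g)$ is $t_lu_i^*(\sum_j t_ju_j)g$, which is $0$. So the self-adjoint elements $P$ and $Q\otimes g$ commute, and $\phi(P)\phi(Q\otimes g)=0$. Computing the entries of this product with \eqref{Pu} proves the claim.

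Every $h\in D_{\sa}$ has the form $r(u+u^*)$, with $r\in\R$ and $u$ unitary. Define
\[
\psi(h)=r(\theta(u)+\theta(u)^*).
\]
By \eqref{annihilate} with $g=1$, the map $\psi$ is well defined and $\R$-linear; the relations needed involve at most six unitaries. It is unital, and it preserves squares because $h^2=r^2(u^2+u^{*2})+2r^2$. It remains to show that $\psi=\phi_0$.

Let $d\in D_{\sa}$, $a=\psi(d)$ and $b=\phi_0(d)$. Both $\psi$ and $\phi_0$ commute with continuous functional calculus. By \eqref{annihilate}, $hg=0$ implies $\psi(h)\phi_0(g)=0$. Hence
\[
(a-s)_+(b-s)_-=0=(a-s)_-(b-s)_+\quad\hbox{for all }s\in\R.
\]
In $N_0^{**}$, the first equation gives $1_{(s,\infty)}(a)\leq 1_{[s,\infty)}(b)$. Taking the supremum over $s>t$ we get $1_{(t,\infty)}(a)\leq 1_{(t,\infty)}(b)$ for all $t$. The second equation gives the reverse inequality. Thus $a=b$.
\end{proof}

\begin{lemma}\label{factor}
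Let $\rho$ be an extreme point of $T_1(D)$, and suppose that the factor $M=\pi_\rho(D)''$ is isomorphic to $M^{\op}$. Let $N$ be a von Neumann algebra with a faithful normal tracial state $\tau$. If there is a unital Jordan homomorphism $J\colon D\to N$ with $\tau\circ J=\rho$, then $M$ is isomorphic to a von Neumann subalgebra of $N$.
\end{lemma}

\begin{proof}
By \cite[Theorem 3.3]{stormer}, there is a central projection $z\in J(D)''$ such that $zJ$ is a homomorphism and $(1-z)J$ is an anti-homomorphism. The traces $\tau(zJ(\cdot))$ and $\tau((1-z)J(\cdot))$ are dominated by $\rho$, so they are multiples of $\rho$. Hence both maps extend normally to $M$. Compose the second with an anti-automorphism of $M$ and add it to the first. The sum is a unital normal *-homomorphism, which is injective since $M$ is a factor.
\end{proof}

\section{Transfer of commuting pairs}\label{sec:transfer}
Throughout this section $E$ denotes a unital C*-algebra with $T_1(E)\neq\varnothing$, $R$ a nonempty set of self-adjoint contractions in $E$, and $\kappa$ an infinite cardinal.

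\subsection{The algebras $B(R,\kappa)$}
Let $\Omega=R\times\kappa$. For $i=(d,\alpha)\in\Omega$, let $Y_i$ be the spectrum of $d$, regarded as a set of scalars in $E$, and let $X_i=Y_i\cup\{d\}$. Form the compact spaces
\[
Y=\prod_{i\in\Omega}Y_i\ \subseteq\ X=\prod_{i\in\Omega}X_i.
\]
Let $b_i\in C(X,E)$ be the coordinate function $b_i(x)=x_i$. We define $B=B(R,\kappa)$ as the C*-subalgebra of $C(X,E)$ generated by $1$ and the elements $b_i$. For $S\subseteq\Omega$, set $B_S=C^*(1,b_i:i\in S)$.

Each $x\in X$ gives an evaluation map $\ev_x\colon B\to E$. For $y\in Y$ this map is scalar valued. It is then a character of $B$, which we denote by $\chi_y$.

If $|R|\leq\kappa$, then $B$ is generated by the $\kappa$ unitaries $\exp(\mathrm{i}b_i)$. So $B$ is a quotient of $C^*(\F_\kappa)$, and $T_1(B)$ is isomorphic to a closed face of $T_1(C^*(\F_\kappa))$.

\subsection{Free sets}
Let $\Psi$ map the two-element subsets of $\kappa$ to subsets of $\kappa$. A set $H\subseteq\kappa$ is \emph{free} for $\Psi$ if $\gamma\notin \Psi\{\alpha,\beta\}$ for all distinct $\alpha,\beta,\gamma\in H$. We use two classical results:
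\begin{enumerate}
\item (Hajnal and M\'at\'e, \cite{HM}; see also the introduction of \cite{komjath-shelah}.) If $\kappa\geq\aleph_2$ and $\Psi$ has finite values, then $\Psi$ has free sets of every finite size.
\item (Erd\H{o}s and Rado, \cite{ER}.) If $\nu$ is infinite and $\kappa>2^{2^\nu}$, then every finite coloring of the three-element subsets of $\kappa$ has a homogeneous set of order type $\nu^+$.
\end{enumerate}

\begin{lemma}\label{free}
For $i,j\in\Omega$, let $S(i,j)$ be a subset of $\Omega$ containing $i$ and $j$. Assume one of the following:
\begin{enumerate}[\rm (a)]
\item $R$ is finite, $\kappa\geq\aleph_2$, and each $S(i,j)$ is finite;
\item $|R|\leq\lambda$ for an infinite cardinal $\lambda$, $\kappa>2^{2^{\lambda^+}}$, and each $S(i,j)$ is countable.
\end{enumerate}
Then there exist $i_d\in\{d\}\times\kappa$, for $d\in R$, and a point $x\in X$ with $x_{i_d}=d$ for all $d$, such that the following holds. For all $\rho\in T_1(E)$ and all commuting $d,e\in R$, there is a Radon probability measure $\mu$ on $Y$ with
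\begin{equation}\label{classical}
\rho\circ\ev_x=\int_Y\chi_y\,d\mu(y)\quad\hbox{on }B_{S(i_d,i_e)}.
\end{equation}
In particular, $\rho(w(d,e))=\int w(y_{i_d},y_{i_e})\,d\mu(y)$ for every word $w$.
\end{lemma}

\begin{proof}
Let $\Psi\{\alpha,\beta\}$ be the set of second coordinates of elements of the sets $S(i,j)$, with $i,j\in R\times\{\alpha,\beta\}$. We first find a free set $H$ with $|H|\geq\max(|R|,3)$. In case (a), this is the theorem of Hajnal and M\'at\'e. In case (b), the values of $\Psi$ have cardinality at most $\lambda$. Color each triple $\alpha<\beta<\gamma$ by the truth values of the statements
\[
\alpha\in \Psi\{\beta,\gamma\},\qquad\beta\in \Psi\{\alpha,\gamma\},\qquad\gamma\in \Psi\{\alpha,\beta\},
\]
and let $H$ be homogeneous of order type $\lambda^{++}$. If one of the statements held on all triples from $H$, then some value of $\Psi$ would contain $\lambda^+$ elements of $H$. So $H$ is free.

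Choose distinct $\alpha_d\in H$ for $d\in R$, and set $i_d=(d,\alpha_d)$. Then
\begin{equation}\label{avoid}
i_c\notin S(i_d,i_e)\quad\hbox{whenever }c\notin\{d,e\}.
\end{equation}
(When $d=e$, apply freeness with a third element of $H$.) Fix $y^0\in Y$. Let $x$ have coordinate $d$ at $i_d$, for each $d\in R$, and agree with $y^0$ elsewhere.

Let $d,e\in R$ commute, and let $\Sigma\subseteq\R^2$ be their joint spectrum. For $(s,t)\in\Sigma$, let $y(s,t)\in Y$ have coordinates $s$ at $i_d$ and $t$ at $i_e$, and agree with $y^0$ elsewhere. By \eqref{avoid}, $\ev_x$ sends each generator of $B_{S(i_d,i_e)}$ other than $b_{i_d}$ and $b_{i_e}$ to the corresponding coordinate of $y^0$. So it maps $B_{S(i_d,i_e)}$ into $C^*(1,d,e)=C(\Sigma)$, and its composition with evaluation at $(s,t)$ agrees there with $\chi_{y(s,t)}$. The trace $\rho$ induces a measure on $\Sigma$. We let $\mu$ be its image under $(s,t)\mapsto y(s,t)$.
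\end{proof}

\subsection{The transfer theorem}

\begin{theorem}\label{transfer}
Let $A$ be a unital C*-algebra, and let $\sigma\mapsto\tilde\sigma$ be an isomorphism from $T_1(B(R,\kappa))$ onto a closed face of $T_1(A)$.
\begin{enumerate}[\rm (i)]
\item Suppose that $R$ is finite and $\kappa\geq\aleph_2$. Given $\rho\in T_1(E)$ and $k\geq 1$, there exist $\tau\in T_1(A)$ and self-adjoint contractions $a_d\in A$, for $d\in R$, such that
\begin{equation}\label{approx}
|\tau(w(a_d,a_e))-\rho(w(d,e))|\leq 1/k
\end{equation}
for all commuting $d,e\in R$ and all words $w$ of length at most $k$.

\item Suppose that $|R|\leq\lambda$, with $\lambda$ infinite, and $\kappa>2^{2^{\lambda^+}}$. Then there is $x\in X$ with $R\subseteq\ev_x(B)$ and with the following property. Set $\tau_\rho=(\rho\circ\ev_x)^\sim$ and $F=\{\tau_\rho:\rho\in T_1(E)\}$. There are self-adjoint contractions $\phi(d)\in\overline A^F$, for $d\in R$, such that
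\[
\tau_\rho\big(w(\phi(d),\phi(e))\big)=\rho(w(d,e))
\]
for all $\rho\in T_1(E)$, all commuting $d,e\in R$, and all words $w$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $i\in\Omega$. The function $\tilde\chi_y\mapsto y_i$, defined on $\{\tilde\chi_y:y\in Y\}$, satisfies the hypothesis of Lemma \ref{sharp}, the required extensions being $\tilde\sigma\mapsto\sigma(u(b_i))$. So there are self-adjoint contractions $a_{i,n}\in A$ such that
\begin{equation}\label{ain}
\|a_{i,n}-y_i\|_{2,\tilde\chi_y}\leq 1/n\quad\hbox{for all }y\in Y\hbox{ and }n\geq1.
\end{equation}

For $a\in A$, the function $\sigma\mapsto\tilde\sigma(a)$ is continuous and affine on $T_1(B)$. It is thus a uniform limit of evaluations at polynomials in the $b_i$. Hence, for each $\delta>0$ there is a finite set $S\subseteq\Omega$ such that
\begin{equation}\label{support}
\sigma|_{B_S}=\sigma'|_{B_S}\quad\Longrightarrow\quad|\tilde\sigma(a)-\tilde\sigma'(a)|\leq\delta,
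\end{equation}
and there is a countable set $S$ for which this holds with $\delta=0$. Also, if $\sigma'=\int\chi_y\,d\mu(y)$, then $\tilde\sigma'(a)=\int\tilde\chi_y(a)\,d\mu(y)$.

(i) Set $n=k(k+1)$. For $i,j\in\Omega$, choose a finite set $S(i,j)\ni i,j$ satisfying \eqref{support}, with $\delta=1/n$, for all $a=w(a_{i,n},a_{j,n})$ with $w$ of length at most $k$. Obtain $(i_d)$ and $x$ from Lemma \ref{free}. Set $\tau=(\rho\circ\ev_x)^\sim$ and $a_d=a_{i_d,n}$. Let $d,e$ commute and let $\mu$ be as in \eqref{classical}. By \eqref{support},
\[
\Big|\tau(w(a_d,a_e))-\int\tilde\chi_y(w(a_d,a_e))\,d\mu(y)\Big|\leq \frac1n.
\]
By \eqref{ain} and \eqref{words}, the integral is within $k/n$ of $\int w(y_{i_d},y_{i_e})\,d\mu(y)=\rho(w(d,e))$. This proves \eqref{approx}.

(ii) For $i,j\in\Omega$, choose a countable set $S(i,j)\ni i,j$ satisfying \eqref{support}, with $\delta=0$, for all $a$ in the separable algebra $A_{ij}=C^*(1,a_{i,n},a_{j,n}:n\geq1)$. Obtain $(i_d)$ and $x$ from Lemma \ref{free}. Let $\rho\in T_1(E)$, let $d,e$ commute, and let $\mu$ be as in \eqref{classical}. Then
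\begin{equation}\label{exact}
\tau_\rho(a)=\int\tilde\chi_y(a)\,d\mu(y)\quad\hbox{for all }a\in A_{i_di_e}.
\end{equation}
Take $e=d$ and $a=(a_{i_d,n}-a_{i_d,m})^2$. By \eqref{ain}, we get
\[
\|a_{i_d,n}-a_{i_d,m}\|_{2,\tau_\rho}\leq \frac1n+\frac1m\quad\hbox{for all }\rho\in T_1(E).
\]
So the sequence $(a_{i_d,n})_n$ defines an element $\phi(d)\in\overline A^F$. Now take $a=w(a_{i_d,n},a_{i_e,n})$ in \eqref{exact}, use \eqref{ain} and \eqref{words}, and let $n\to\infty$. This gives the desired equation.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{classes}}\label{sec:proofs}

\subsection{Encoding a C*-algebra}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E=M_6\otimes D$ and let $R$ be the unit ball of $E_{\sa}$. Let $\lambda$ be the cardinality of $D$, let $\kappa>2^{2^{\lambda^+}}$, and set $B=B(R,\kappa)$. Suppose that $T_1(B)$ is isomorphic to a closed face of $T_1(A)$. Let $x$, $F$ and $\phi$ be as in Theorem \ref{transfer} (ii).

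Since $\ev_x\colon B\to E$ is onto, $\rho\mapsto\rho\circ\ev_x$ is an isomorphism from $T_1(E)$ onto a closed face of $T_1(B)$. So $F$ is a closed face of $T_1(A)$, and $\rho\mapsto\tau_\rho$ is an isomorphism onto $F$. By Lemma \ref{moments}, $\phi$ extends to a piecewise homomorphism. By Theorem \ref{linearity}, $d\mapsto\phi(1\otimes d)$ extends to a unital Jordan homomorphism $\Phi\colon D\to\overline A^F$. We have $\tau_\rho\circ\Phi=\rho(1\otimes\cdot)$, and $\rho\mapsto\rho(1\otimes\cdot)$ is an isomorphism from $T_1(E)$ onto $T_1(D)$. Thus $B$ has the required property. So does $C^*(\F_\kappa)$, because $T_1(B)$ is isomorphic to a closed face of its trace simplex.
\end{proof}

\begin{remark}
For $D=\C$ the sets $X_i$ are finite, so $B$ is an AF C*-algebra. Its trace simplex is not the simplex of invariant probability measures of any group of homeomorphisms of a compact Hausdorff space $Z$. (Compare with \cite{downarowicz} for metrizable simplices.) Indeed, Lemma \ref{lifting} holds for the set of invariant measures in $T_1(C(Z))$, since the Jordan decomposition of an invariant signed measure is invariant. The proof of Theorem \ref{transfer} uses the face property only through that lemma. We would thus get a piecewise homomorphism from $(M_6)_{\sa}$ to a commutative C*-algebra. Composing with a character and applying Gleason's theorem would give a state of $M_6$ that is $0$ or $1$ on every projection. No such state exists.
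\end{remark}

\subsection{Simple examples}
The next lemma is a variant of the familiar way of making an inductive limit simple by adding summands of small trace. Tensor products are minimal.

\begin{lemma}\label{simple}
Let $B$ be a unital C*-algebra with a faithful tracial state $\sigma_0$. Then $T_1(B)\cong T_1(B_\infty)$ for a simple, unital C*-algebra $B_\infty$, which is exact if $B$ is exact.
\end{lemma}

\begin{proof}
For a unital C*-algebra $C$ with a given faithful tracial state, let $C^\sharp$ be the reduced free product of $M_2(C)$ and $M_3$ with respect to the normalized traces. It contains $C$ unitally, and its trace extends that of $C$. There are unitaries $a\in M_2(C)$ and $b,c\in M_3$ such that $a$, $b$, $c$ and $b^*c$ have trace $0$. By Avitzour's theorem, $C^\sharp$ is therefore simple and has a unique tracial state (\cite{avitzour}). It is exact if $C$ is exact (\cite{dykema}).

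Set $B_0=B$, $m_k=2^{k+1}$, and $B_{k+1}=M_{m_k}(B_k\otimes B_k^\sharp)$, endowed with the product trace, which is faithful. Embed $B_k$ in $B_{k+1}$ by
\[
b\mapsto\mathrm{diag}(b\otimes1,\dots,b\otimes1,1\otimes b),
\]
and let $B_\infty$ be the inductive limit. Every nonzero element of $B_k$ is full in $B_{k+1}$, so $B_\infty$ is simple. It is exact if $B$ is.

Since $B_k^\sharp$ has a unique tracial state, every tracial state of $B_{k+1}$ is a product. This identifies each $T_1(B_k)$ with $T_1(B)$. The connecting maps become the injective maps $\sigma\mapsto\sigma_0+(1-\frac1{m_k})(\sigma-\sigma_0)$. Their projective limit is isomorphic to $\sigma_0+t(T_1(B)-\sigma_0)$, where $t=\prod_k(1-\frac1{m_k})$. As $t>0$, this set is isomorphic to $T_1(B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classes} (i) and (ii)]
Let $\Gamma$ be a countable group with infinite conjugacy classes, and apply Theorem \ref{main} to $D=C^*_r(\Gamma)$. The space $X$ carries a product measure of full support, and $D$ has a faithful trace. So $B$ has a faithful tracial state, and Lemma \ref{simple} gives a simple, unital $B_\infty$ with the same trace simplex. If $\Gamma$ is exact, then so are $B\subseteq C(X,M_6(D))$ and $B_\infty$.

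Suppose that $T_1(A)\cong T_1(B_\infty)$. Let $\tau\in F$ be such that $\tau\circ\Phi$ is the canonical trace of $D$. The factor $L(\Gamma)$ is isomorphic to its opposite. By Lemma \ref{factor}, applied to $\pi_\tau\circ\Phi$, it is a von Neumann subalgebra of $\pi_\tau(A)''$. Since $\tau$ is faithful on $\pi_\tau(A)''$, there is a normal conditional expectation onto $L(\Gamma)$.

(i) Take $\Gamma=\F_2$. If $A$ were nuclear, then $\pi_\tau(A)''$ would be injective, and so would $L(\F_2)$. This is false.

(ii) Take $\Gamma=\Gamma_0*\Z$, with $\Gamma_0$ countable and non-exact (\cite{osajda}). A von Neumann algebra with a weakly dense exact C*-subalgebra is weakly exact, and weak exactness passes to ranges of normal conditional expectations. Further, $L(\Gamma)$ is weakly exact only if $\Gamma$ is exact. (See \cite{ozawaexact} and \cite[Chapter 14]{BO} for these three facts.) So $A$ is not exact.
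\end{proof}

\subsection{Free groups}

\begin{proposition}\label{CEP}
Let $A$ be a unital C*-algebra. Suppose that the conclusion of Theorem \ref{transfer} (i) holds for every $E$, every finite $R$, and all $\rho$ and $k$. Then $A$ is not nuclear.
\end{proposition}

\begin{proof}
By \cite{MIP}, there is a $\mathrm{II}_1$ factor $M$ with separable predual that does not embed in an ultrapower of the hyperfinite $\mathrm{II}_1$ factor. Let $D=M\bar\otimes M^{\op}$ and $E=M_6\otimes D$, and let $\rho$ be the trace of $E$. The pairs $\nu=(R,k)$ form a directed set. For each $\nu$ choose $\tau_\nu$ and $a_{d,\nu}$ satisfying \eqref{approx}, and set $a_{d,\nu}=0$ for $d\notin R$. Let $N$ be the tracial ultraproduct of the algebras $N_\nu=\pi_{\tau_\nu}(A)''$ along a cofinal ultrafilter. The elements $\phi(d)=(\pi_{\tau_\nu}(a_{d,\nu}))_\nu\in N$ satisfy the hypothesis of Lemma \ref{moments}. By Theorem \ref{linearity} and Lemma \ref{factor}, $D$ embeds in $N$, and hence so does $M$.

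Suppose that $A$ is nuclear. Then each $N_\nu$ is injective. By Connes's theorem (\cite{connes}), its finitely generated von Neumann subalgebras are hyperfinite. So the *-moments of any finite tuple of contractions in $M$ can be approximated by those of tuples of contractive matrices. This means that $M$ embeds in an ultrapower of the hyperfinite $\mathrm{II}_1$ factor, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classes} (iii)]
Set $K=T_1(C^*(\F_\kappa))$. Let $\kappa\geq\aleph_2$. For every finite $R$, the simplex $T_1(B(R,\kappa))$ is isomorphic to a closed face of $K$. By Theorem \ref{transfer} (i) and Proposition \ref{CEP}, $K$ is not isomorphic even to a closed face of the trace simplex of a unital nuclear C*-algebra.

For $\kappa\leq\aleph_1$ we use the transfinite construction of \cite{GH}. Choose a dense $\Q$-subspace $G\subseteq\Aff(K)$ with $1\in G$ and $|G|\leq\aleph_1$. With the strict order, $G$ is a dimension group whose state space is $K$. Write it as the union of a continuous increasing chain $(G_\xi)_{\xi<\omega_1}$ of countable dimension groups containing $1$. By \cite{EHS, elliott}, each $G_\xi$ is the $K_0$-group of a unital separable AF C*-algebra, and unital positive homomorphisms between such groups lift to unital *-homomorphisms. So we can lift the chain recursively to an inductive system $(A_\xi)_{\xi<\omega_1}$, taking inductive limits at limit ordinals. Its limit $A$ is nuclear. Since $T_1(A_\xi)$ is the state space of $G_\xi$, we have $T_1(A)=\varprojlim T_1(A_\xi)\cong K$.
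\end{proof}

\subsection{Cones of traces}
As in \cite{ERS, MR}, let $T(A)$ be the topological cone of lower semicontinuous traces $A_+\to[0,\infty]$. Recall that $\tau_i\to\tau$ in $T(A)$ if $\limsup\tau_i((a-\epsilon)_+)\leq\tau(a)\leq\liminf\tau_i(a)$ for all $a\in A_+$ and $\epsilon>0$. For a dimension group $G$, the cone $\Hom(G_+,[0,\infty])$ of monoid morphisms has the topology of pointwise convergence.

\begin{corollary}\label{cones}
There is a simple dimension group $G$ such that $\Hom(G_+,[0,\infty])$ is not isomorphic to $T(A)$ for any AF C*-algebra $A$.
\end{corollary}

\begin{proof}
Let $K=T_1(C^*(\F_{\aleph_2}))$, and let $G=\Aff(K)$ with the strict order. Then $\Hom(G_+,[0,\infty])$ consists of the nonnegative multiples of points of $K$, together with a largest element $\infty$. Its only idempotents are $0$ and $\infty$. Suppose that it is isomorphic to $T(A)$, with $A$ AF. The idempotents of $T(A)$ correspond to the closed ideals of $A$, so $A$ is simple. Let $p\in A$ be a nonzero projection. Since $p$ is full, restriction is a linear bijection from $T(A)\setminus\{\infty\}$ onto the cone of finite traces on $pAp$. It is weak* continuous, because $(p-\epsilon)_+=(1-\epsilon)p$ and $a\leq(a-\epsilon)_++\epsilon p$ for $a\in(pAp)_+$.

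Let $\tau_\sigma$ be the trace on $pAp$ corresponding to $\sigma\in K$, and set $m(\sigma)=\tau_\sigma(p)>0$. The map $\sigma\mapsto\tau_\sigma/m(\sigma)$ is a homeomorphism from $K$ onto $T_1(pAp)$. It takes faces to faces, and it is affine on any face where $m$ is constant. Since $m\in\Aff(K)$, the value $m(\sigma)$ depends only on the restriction of $\sigma$ to the subgroup generated by some countable set of generators. The traces equal to $1$ on these generators form a closed face isomorphic to $K$, on which $m$ is constant. So $K$ is isomorphic to a closed face of $T_1(pAp)$. This was ruled out in the proof of Theorem \ref{classes} (iii).
\end{proof}

Replacing $\aleph_2$ by a large enough cardinal, and using Theorem \ref{main} with $D=C^*_r(\F_2)$, one obtains the corollary without appeal to \cite{MIP}.

\section{Actions on the Poulsen simplex}\label{sec:actions}
The Poulsen simplex is the unique nontrivial metrizable Choquet simplex with dense extreme points (\cite{LOS}). An action $\alpha$ on $A$ induces the action $g\tau=\tau\circ\alpha_g^{-1}$ on $T_1(A)$.

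\subsection{Permuting the generators}
Here the continuity of the action takes the place of the free set theorem.

\begin{proof}[Proof of Theorem \ref{actions} (i)]
Let $u_0,u_1,\dots$ be the generators of $C^*(\F_{\aleph_0})$, and let $\beta_g(u_n)=u_{g(n)}$. The trace simplex of this algebra is the Poulsen simplex by \cite{OSV}. Let $\alpha$ be a continuous action of $\Sym(\N)$ on a unital C*-algebra $A$, and let $\sigma\mapsto\tilde\sigma$ be an equivariant isomorphism from $T_1(C^*(\F_{\aleph_0}))$ onto $T_1(A)$. We verify the hypothesis of Proposition \ref{CEP}.

Let $E$, $R$, $\rho$ and $k$ be given, and set $\delta=1/(2k^2)$. By Lemma \ref{sharp}, there is a self-adjoint contraction $a\in A$ with $\|a-\mathrm{Re}\,\chi(u_0)\|_{2,\tilde\chi}\leq\delta$ for all one-dimensional representations $\chi$. By continuity, there is a finite set $S\ni0$ such that $\|\alpha_g(a)-a\|\leq\delta$ whenever $g$ fixes $S$ pointwise. Choose distinct $n_d\notin S$, for $d\in R$. Let $a_d$ be the image of $a$ under the transposition of $0$ and $n_d$. Then $\|a_d-\mathrm{Re}\,\chi(u_{n_d})\|_{2,\tilde\chi}\leq\delta$ for all $\chi$. Also, $\|\alpha_g(a_d)-a_d\|\leq\delta$ whenever $g$ fixes $S\cup\{n_d\}$ pointwise.

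Define $\pi\colon C^*(\F_{\aleph_0})\to E$ by sending $u_{n_d}$ to $d+\mathrm{i}(1-d^2)^{1/2}$, for $d\in R$, and the other generators to $1$. Set $\sigma=\rho\circ\pi$. Let $d,e\in R$ commute, and let $w$ have length at most $k$. Let $\pi'$ agree with $\pi$ on $u_{n_d}$ and $u_{n_e}$ and send the other generators to $1$. Its range is commutative, so $\sigma'=\rho\circ\pi'$ is a mixture of one-dimensional representations. By \eqref{words},
\[
|\tilde\sigma'(w(a_d,a_e))-\rho(w(d,e))|\leq k\delta.
\]
Choose permutations $g_j$ fixing $S\cup\{n_d,n_e\}$ pointwise and such that $g_j^{-1}(n_c)\to\infty$ for all $c\notin\{d,e\}$. Then $\sigma\circ\beta_{g_j}\to\sigma'$, and so $\tilde\sigma\circ\alpha_{g_j}\to\tilde\sigma'$. Each $\alpha_{g_j}$ moves $w(a_d,a_e)$ by at most $k\delta$. Hence
\[
|\tilde\sigma(w(a_d,a_e))-\tilde\sigma'(w(a_d,a_e))|\leq k\delta.
\]
The two estimates give \eqref{approx} with $\tau=\tilde\sigma$.
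\end{proof}

\subsection{Adding extreme points}
By a $G$-simplex we mean a metrizable Choquet simplex with an action of the group $G$ by affine homeomorphisms. We use freely that a projective limit of Choquet simplices is a Choquet simplex.

\begin{lemma}\label{gluing}
Let $K$ be a $G$-simplex, $W$ a compact metrizable space, and $q\colon W\to K$ a continuous map. Let $\cdot_n$, for $n\geq1$, be actions of $G$ on $W$ by homeomorphisms such that, for each $g$, $q(g\cdot_nw)\to gq(w)$ uniformly in $w$. Then there is a $G$-simplex $K'$, containing $K$ as an invariant closed face, with the following properties:
\begin{enumerate}[\rm (i)]
\item $K'$ has extreme points $[n,w]$, depending continuously on $w\in W$, such that $g[n,w]=[n,g\cdot_nw]$ and $\lim_n[n,w]=q(w)$.
\item There is a continuous affine retraction $r\colon K'\to K$ with $r[n,w]=q(w)$. It is equivariant if $q$ is equivariant for all the actions $\cdot_n$.
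\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be the space of sequences $(f,h_1,h_2,\dots)$, with $f\in\Aff(K)$ and $h_n\in C(W,\R)$, such that $h_n\to f\circ q$ uniformly. With the coordinatewise order it is a separable, complete order unit space. The group $G$ acts coordinatewise, using $\cdot_n$ on $h_n$. The hypothesis ensures that this action preserves $V$. Let $K'$ be the state space of $V$.

The sequences with $h_n=f\circ q$ for all $n>m$ form a subspace isomorphic to $\Aff(K)\oplus C(W,\R)^m$. These subspaces increase and have dense union. So $K'$ is a projective limit of Choquet simplices. Let $1_n\in V$ have $h_n=1$ and all other coordinates $0$. The states vanishing on every $1_n$ are the evaluations of $f$ at points of $K$, so $K$ is a closed face. The states equal to $1$ on $1_n$ form a closed face isomorphic to the set of probability measures on $W$. Its extreme points are the states $[n,w]$ that evaluate $h_n$ at $w$, and these satisfy (i). Finally, let $r$ be dual to the map $f\mapsto(f,f\circ q,f\circ q,\dots)$.
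\end{proof}

The next lemma is an equivariant form of the universality of the Poulsen simplex (\cite{LOS}).

\begin{lemma}\label{poulsen}
Let $H$ be a subgroup of a countable group $\Gamma$, and let $L$ be an $H$-simplex. There is an action of $\Gamma$ on the Poulsen simplex having $L$, with its given action, as an $H$-invariant closed face.
\end{lemma}

\begin{proof}
Consider the pairs $(t,\varphi)$, with $t\in\R$ and $\varphi\colon\Gamma\to\Aff(L)$, such that $\varphi(gh)=h^{-1}\varphi(g)$ for $h\in H$, and such that $gH\mapsto\|\varphi(g)-t\|$ belongs to $c_0(\Gamma/H)$. They form a separable, complete order unit space on which $\Gamma$ acts by left translation. This space is the closure of an increasing union of spaces of the form $\R\oplus\Aff(L)^m$. So its state space $K_0$ is a $\Gamma$-simplex. The map $(t,\varphi)\mapsto\varphi(1)$ is an $H$-equivariant projection onto a direct summand, so it identifies $L$ with an $H$-invariant closed face of $K_0$.

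Given $K_m$, apply Lemma \ref{gluing} with $W=K_m$, with $q$ the identity, and with each $\cdot_n$ equal to the given action. We get a $\Gamma$-simplex $K_{m+1}\supseteq K_m$ and an equivariant retraction $r_m\colon K_{m+1}\to K_m$ that maps the extreme points of $K_{m+1}$ onto $K_m$. Let $P=\varprojlim(K_m,r_m)$. The points of $P$ whose coordinates from the $m$-th on lie in $K_m$ form an invariant closed face isomorphic to $K_m$. So the extreme points of each $K_{m+1}$ are extreme in $P$. By the choice of $r_m$, every point of $P$ agrees up to the $m$-th coordinate with one of them. Thus the extreme points are dense, and $P$ is the Poulsen simplex.
\end{proof}

\subsection{An action that does not lift}
Let $H=\Z^2\rtimes\SL_2(\Z)$. The pair $(H,\Z^2)$ has relative property (T). By \cite[Lemma 1.1]{NPS}, there are a finite set $Q\subseteq H$ and $\delta>0$ with the following property: if a projective unitary representation of $H$ has a unit vector that is moved by less than $\delta$ by each element of $Q$, then its 2-cocycle restricts to a coboundary on $\Z^2$. As in \cite{NPS, ISW}, consider the normalized 2-cocycles
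\[
c_n\big((v,s),(v',s')\big)=\exp\big(\mathrm{i}\det(v,sv')/n\big),\qquad n\geq1.
\]
They converge pointwise to $1$. Their restrictions to $\Z^2$ are not symmetric, so they are not coboundaries.

In this subsection, $Y$ denotes the compact group $\T^H$, with its Haar measure and the shift action $(gy)(h)=y(g^{-1}h)$. Define also
\[
(g\cdot_ny)(h)=c_n(g,g^{-1}h)\,y(g^{-1}h).
\]
These maps preserve the measure and commute with multiplication by scalars $z\in\T$. The cocycle identity gives
\begin{equation}\label{twisted}
g\cdot_n(g'\cdot_ny)=c_n(g,g')\,\big((gg')\cdot_ny\big).
\end{equation}
So $\cdot_n$ induces an action of $H$ on $W=Y/\T$. Let $K$ be the simplex of probability measures on $Y$, with the shift action. Let $q\colon W\to K$ send a circle $\T y$ to the uniform measure on it. For each $g$ we have $g\cdot_ny\to gy$ uniformly in $y$, so Lemma \ref{gluing} applies. Denote the resulting $H$-simplex by $L$.

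\begin{proposition}\label{nolift}
Let $\alpha$ be an action of $H$ on a unital C*-algebra $A$. Then $L$ is not equivariantly isomorphic to an invariant closed face of $T_1(A)$.
\end{proposition}

\begin{proof}
Suppose that it is. Let $\tau_y$ be the trace corresponding to the point mass at $y\in Y$, and $\tau_{n,y}$ the trace corresponding to $[n,\T y]$. Then
\begin{equation}\label{limit}
\tau_{n,g\cdot_ny}=\tau_{n,y}\circ\alpha_g^{-1}\quad\hbox{and}\quad\lim_n\tau_{n,y}=\int_\T\tau_{zy}\,dz.
\end{equation}
Choose $0<\epsilon<1$ with $2\epsilon/(1-\epsilon)<\delta$. Lemma \ref{sharp} applies to the real and imaginary parts of the function $\tau_y\mapsto y(1)$, since affine functions on $K$ extend to $L$ through the retraction. We obtain $a\in A$ with $\|a-y(1)\|_{2,\tau_y}\leq\epsilon$ for all $y$. By equivariance, $\|\alpha_g(a)-y(g)\|_{2,\tau_y}\leq\epsilon$ for all $g$ and $y$. Set
\[
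\xi_g(y)=\overline{y(g)}\,\alpha_g(a).
\]
Applying the last inequality at $zy$, we get $\|\xi_g(y)-z\|_{2,\tau_{zy}}\leq\epsilon$ for all $z\in\T$. Therefore
\begin{equation}\label{xig}
\|\xi_g(y)-\xi_1(y)\|_{2,\tau_{zy}}\leq2\epsilon\quad\hbox{and}\quad\|\xi_1(y)\|_{2,\tau_{zy}}\geq1-\epsilon.
\end{equation}

Consider the continuous maps $\xi\colon Y\to A$ such that $\xi(zy)=\bar z\xi(y)$ for $z\in\T$. They include the $\xi_g$. Let $\mathcal H_n$ be the Hilbert space obtained from them by separation and completion for the seminorm given by
\[
\|\xi\|_n^2=\int_Y\|\xi(y)\|_{2,\tau_{n,y}}^2\,dy.
\]
By the first equation in \eqref{limit}, the formula
\[
(U_n(g)\xi)(g\cdot_ny)=\alpha_g(\xi(y))
\]
defines a unitary $U_n(g)$ on $\mathcal H_n$. By \eqref{twisted}, $U_n(g)U_n(g')=c_n(g,g')U_n(gg')$. Since $(g\cdot_ny)(g)=y(1)$, we have $U_n(g)\xi_1=\xi_g$. Now \eqref{limit}, \eqref{xig} and dominated convergence give
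\[
\lim_n\|U_n(g)\xi_1-\xi_1\|_n\leq2\epsilon\quad\hbox{and}\quad\lim_n\|\xi_1\|_n\geq1-\epsilon.
\]
So, for large $n$, each element of $Q$ moves the unit vector $\xi_1/\|\xi_1\|_n$ by less than $\delta$. Hence $c_n$ restricts to a coboundary on $\Z^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{actions} (ii)]
By Lemma \ref{poulsen}, there is an action of $\Gamma$ on the Poulsen simplex having $L$ as an $H$-invariant closed face. If it lifted to a unital C*-algebra, the restriction of the lift to $H$ would contradict Proposition \ref{nolift}.
\end{proof}

\end{document}
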